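# Query Complexity Bounds Linear in 1/p for Stochastic Matching via Replace-One Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the stochastic matching problem, each edge of a known graph exists independently with probability at least $p$. One must choose in advance a few edges to query at each vertex, so that the existing queried edges contain a nearly optimal matching. Order $1/p$ queries per vertex are necessary. It has been open whether this order suffices for a $(1-\epsilon)$-approximation, and for weighted graphs no bound polynomial in $1/p$ was known. This paper shows that $\mathrm{poly}(1/\epsilon)/p$ queries suffice for every graph and all weights. For unit weights we obtain $\widetilde O(1/(\epsilon p)+1/\epsilon^4)$ and prove a lower bound of $\Omega(1/(\epsilon p))$. The two agree up to logarithms in $1/\epsilon$ when $p\le\epsilon^3$. The proofs replace the local algorithms of earlier analyses with average replace-one stability, which has been used to remove metric entropy from sample complexity bounds in stochastic programming.

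**Keywords:** stochastic matching, query complexity, algorithmic stability, sparsification

## 1 Introduction

The subject of this paper is the two-stage problem

$$\max\big\{\,\mathbb E[\mu(H(X))]\;:\;H\subseteq E,\ H\text{ has maximum degree at most }\Delta\,\big\}.\tag{1}$$

Here $(V,E)$ is a finite simple graph with weights $w_e>0$. The vector $X=(X_e)$ consists of independent Bernoulli variables with means $p_e\ge p>0$. For $S\subseteq E$, the set of *realized* edges is $S(X):=\{e\in S:X_e=1\}$, and $\mu(S)$ is the largest weight of a matching in $S$. The query set $H$ may be random, but it is chosen independently of $X$.

Let $\mathrm{OPT}:=\mathbb E[\mu(E(X))]$. We call $H$ *$\epsilon$-accurate* if $\mathbb E[\mu(H(X))]\ge(1-\epsilon)\mathrm{OPT}$. Blum et al. (2015) introduced the problem for kidney exchange, where a query is a costly compatibility test.

A *policy* $\Pi$ is a possibly randomized rule that maps $X$ to a matching in $E(X)$. Its marginals are $q_e:=\Pr[e\in\Pi(X)]$ and its value is $\mathrm{val}(\Pi):=\sum_e w_eq_e$. A policy that always returns a maximum-weight matching has value $\mathrm{OPT}$. We begin with two procedures.

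- **Algorithm 1** (Behnezhad et al., 2019). Simulate $R$ independent copies of $X$, apply $\Pi$ to each, and query the union of the $R$ matchings. The maximum degree is at most $R$.
- **Algorithm 2.** Split the edges into weight classes $\mathcal E_j:=\{e:\epsilon^{-j}\le w_e<\epsilon^{-j-1}\}$, $j\in\mathbb Z$. For each nonempty class, run Algorithm 1 with a maximum-weight policy on the window $\mathcal W_j:=\mathcal E_{j-1}\cup\mathcal E_j\cup\mathcal E_{j+1}$. Let $H_0$ be the union of the outputs. Each vertex retains its $7R$ heaviest edges of $H_0$, and an edge is queried if both endpoints retain it.

Our concern is the smallest $\Delta$, as a function of $\epsilon$ and $p$ alone, that guarantees an $\epsilon$-accurate query set. The benchmarks known to us are as follows.

**Existing bounds for $\epsilon$-accuracy.** *For unit weights, $\Delta=(1/p)^{c(\epsilon)}$ suffices, where the exponent grows as $\epsilon\to0$ (Azarmehr et al., 2025). For arbitrary weights, some $\Delta$ independent of the graph suffices, but the known bound is superpolynomial in $1/p$ (Behnezhad and Derakhshan, 2020).*

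On the other side, $\Delta=\Omega(1/p)$ is necessary, since otherwise most vertices of a complete graph have no realized queried edge. Budgets near this order have been shown to give only fixed ratios, such as $0.68$ for general graphs. This leaves the following question.

**The open question:** *For each fixed $\epsilon>0$, do $O(1/p)$ queries per vertex suffice for $\epsilon$-accuracy, at least for unit weights?*

We answer it affirmatively for all weights, through three sets of results. The constant multiples of $\epsilon$ in the formal statements are absorbed here.

**(a)** If all weights lie within a factor $W$ of each other, Algorithm 1 is $\epsilon$-accurate with (Theorem 1)
$$R=O\Big(W\ln\tfrac1\epsilon\cdot\Big[\frac1{\epsilon^2p}+\frac1{\epsilon^4}\Big]\Big).$$

**(b)** For arbitrary weights, Algorithm 2 is $\epsilon$-accurate with (Theorem 2)
$$\Delta=O\Big(\ln\tfrac1\epsilon\cdot\Big[\frac1{\epsilon^5p}+\frac1{\epsilon^7}\Big]\Big).$$

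**(c)** For unit weights, a third procedure is $\epsilon$-accurate with (Theorem 3)
$$\Delta=O\Big(\frac{\ln^3(1/\epsilon)}{\epsilon p}+\frac{\ln^2(1/\epsilon)}{\epsilon^4}\Big).$$

Appendix B shows that every procedure needs $\Omega(1/(\epsilon p))$ queries and that Algorithm 1 needs $R=\Omega(1/(\epsilon^2p))$. Hence for unit weights and small $p$, the leading terms in (a) and (c) are both sharp up to logarithms in $1/\epsilon$.

The guiding idea comes from Liu and Tong (2024). They bound the error of sample average approximation without covering numbers, by showing that the solution of a regularized problem moves little, on average, when one data point is replaced with an independent copy. We treat the edges as the data points. After a regularization by random perturbations and vertex prices, replacing one edge changes the covered vertices in at most two places, and on average it rarely changes them at all. This bounds all correlations between vertices at once, with no dependence on degrees or on $p$.

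### 1.1 Organization

Section 2 reviews earlier work and attributes the tools we borrow. Section 3 states and proves the upper bounds, and Section 4 concludes. Appendix A proves three auxiliary lemmas, and Appendix B proves the lower bounds.

### 1.2 Notations

For a vector $y$ on the edges, we write $y(S):=\sum_{e\in S}y_e$. We write $(a)_+:=\max\{a,0\}$, and $\triangle$ denotes symmetric difference. The largest weight is $w_{\max}$. Sums over $u,v\in V$ run over ordered pairs and include $u=v$. The notation $\widetilde O$ hides powers of $\ln(1/\epsilon)$ only. Throughout Section 3 and Appendix A, $\epsilon\in(0,1/4]$. We repeatedly use
$$(a-\epsilon)_+\le a^2/(4\epsilon)\qquad\text{for all }a\in\mathbb R.\tag{2}$$

**Table 1.** Queries per vertex for general graphs.

| Result | Weights | Ratio | Queries per vertex |
|---|---|---|---|
| Assadi and Bernstein (2019) | unit | $2/3-\epsilon$ | $O_\epsilon(\ln(1/p)/p)$ |
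| Derakhshan and Saneian (2025) | arbitrary | $0.68$ | $O(1/p)$ |
| Azarmehr et al. (2025) | unit | $1-\epsilon$ | $(1/p)^{c(\epsilon)}$ |
| Behnezhad and Derakhshan (2020) | arbitrary | $1-\epsilon$ | superpolynomial in $1/p$ |
| Theorem 2 | arbitrary | $1-\epsilon$ | $\widetilde O(1/(\epsilon^5p)+1/\epsilon^7)$ |
| Theorem 3 | unit | $1-\epsilon$ | $\widetilde O(1/(\epsilon p)+1/\epsilon^4)$ |
| Proposition 2 (lower bound) | unit | $1-\epsilon$ | $\Omega(1/(\epsilon p))$ |

## 2 Related work

Blum et al. (2015) obtained the ratio $1/2-\epsilon$, and Assadi et al. (2016) reached the same ratio with a budget nearly linear in $1/p$. With budgets of about this size, the ratio was raised by Behnezhad et al. (2019), Assadi and Bernstein (2019), and Derakhshan and Saneian (2025). For bipartite graphs with unit weights, Behnezhad et al. (2022) reached about $0.73$.

The ratio $1-\epsilon$ was first attained by Behnezhad et al. (2020), for unit weights and with a budget quasi-polynomial in $1/p$. Behnezhad and Derakhshan (2020) extended it to weights, and Azarmehr et al. (2025) made the unit-weight budget polynomial in $1/p$. These three papers are the closest to ours. They separate frequently used ("crucial") edges from the rest, and they match the crucial edges so that the vertices left free are nearly independent. They then place a reweighted fractional matching on the free vertices.

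We keep this outline, including the reweighting. The difference is in how near-independence is obtained. The earlier proofs use distributed or local computation algorithms, whose cost grows with the degree of the crucial graph and hence with $1/p$. Proposition 1 below has no such dependence.

Average replace-one stability is due to Shalev-Shwartz et al. (2010), and our use of it is modeled on Liu and Tong (2024). We convert it into a covariance bound with the martingale decomposition behind the inequality of Efron and Stein (1981). That a change to one edge moves an optimal matching along one alternating path or cycle is classical.

Lemma 1 is a fractional form of Vizing's edge-coloring bound. Lemma 2 is a version of the matching composition lemma of Bernstein et al. (2025), and Remark 3 uses the weight shifting of Gupta and Peng (2013). Lemma 3 follows the leave-one-out counting of Gärtner and Welzl (2001) and Calafiore and Campi (2005). We prove all three lemmas in the forms needed.

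## 3 Main Results

Section 3.1 establishes the stability result and analyzes Algorithm 1. Section 3.2 removes the dependence on the weights. Section 3.3 sharpens the dependence on $\epsilon$ for unit weights.

### 3.1 Replace-one stability and bounded weight ratios

The following proposition says that any random matching can be exchanged, at almost no cost, for one whose free vertices are nearly uncorrelated.

**Proposition 1.** *Let $C\subseteq E$, let $M^\circ\subseteq C(X)$ be a random matching, and put $c_v:=\Pr[M^\circ\text{ covers }v]$. There is a random matching $M\subseteq C(X)$, depending only on $(X_e)_{e\in C}$ and on fresh independent randomness, with the following properties. Let $F_v$ be the indicator that $M$ does not cover $v$.*

*(a) $f_v:=\mathbb E[F_v]\ge1-c_v$ for every $v$.*

*(b) $\mathbb E[w(M)]\ge\mathbb E[w(M^\circ)]/(1+\epsilon)$.*

*(c) $\Gamma:=\sum_{u,v\in V}|\mathrm{Cov}(F_u,F_v)|\le4\sum_vc_v$.*

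*Proof.* Step 1 defines $M$ through a regularized problem. Step 2 proves its average replace-one stability, and Step 3 deduces (c).

**Step 1.** Let $U_e$, $e\in C$, be fresh independent uniform variables on $[0,1]$, and put $\widetilde w_e:=w_e(1+\epsilon U_e)$. For prices $\lambda\in\mathbb R^V$, consider
$$\phi(\lambda):=\max\Big\{\sum_{uv\in M'}(\widetilde w_{uv}-\lambda_u-\lambda_v)\;:\;M'\subseteq C(X)\text{ is a matching}\Big\}.\tag{3}$$
For fixed $\lambda$, the maximizer $M_\lambda$ is almost surely unique, because two distinct matchings differ in an edge whose perturbed weight has a density.

The function $g(\lambda):=\mathbb E[\phi(\lambda)]+\sum_vc_v\lambda_v$ is continuous. Since $\phi$ is 1-Lipschitz in each coordinate, uniqueness and dominated convergence give
$$\partial g(\lambda)/\partial\lambda_v=c_v-\Pr[M_\lambda\text{ covers }v].$$

Fix a minimizer $\lambda$ of $g$ over $[0,2w_{\max}]^V$, and let $M:=M_\lambda$. The derivative above is nonnegative if $\lambda_v=0$ and is zero if $0<\lambda_v<2w_{\max}$. If $\lambda_v=2w_{\max}$, then $v$ is never covered, so the derivative equals $c_v\ge0$. Minimality then forces it to be zero. This proves (a), and it shows that
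$$\lambda_v\big(c_v-\Pr[M\text{ covers }v]\big)=0\quad\text{for every }v.$$
Consequently $g(\lambda)=\mathbb E[\widetilde w(M)]\le(1+\epsilon)\mathbb E[w(M)]$. Substituting $M^\circ$ into (3) gives $g(\lambda)\ge\mathbb E[w(M^\circ)]$, which proves (b).

**Step 2.** Let $\xi_e:=(X_e,U_e)$. Replace $\xi_e$ with an independent copy, keeping $\lambda$ and all other variables fixed. Denote the new maximizer by $M^{(e)}$ and its vector of indicators by $F^{(e)}$.

Suppose a component $P$ of $M\triangle M^{(e)}$ does not contain $e$. Its edges are realized in both instances and have the same weights in both. Thus $M\triangle P$ is feasible in the first instance and $M^{(e)}\triangle P$ is feasible in the second. The two switches change the respective objectives by opposite amounts. By uniqueness both changes are strictly negative, which is impossible.

Hence, almost surely, $M\triangle M^{(e)}$ is empty or is one path or cycle containing $e$. Only the ends of a path change their status, so
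$$\|F-F^{(e)}\|_1\le2\cdot\mathbf 1\{e\in M\cup M^{(e)}\}.$$
Since $M$ and $M^{(e)}$ have the same law, (a) yields
$$\sum_{e\in C}\mathbb E\|F-F^{(e)}\|_1^2\le8\,\mathbb E|M|\le4\sum_vc_v.\tag{4}$$

**Step 3.** Order the edges of $C$ and define the martingale differences
$$D_e:=\mathbb E[F\mid\xi_{\le e}]-\mathbb E[F\mid\xi_{<e}]=\mathbb E[F-F^{(e)}\mid\xi_{\le e}]\in\mathbb R^V.$$
By orthogonality, $\mathrm{Cov}(F_u,F_v)=\sum_e\mathbb E[D_{e,u}D_{e,v}]$. Summing absolute values and applying Jensen's inequality,
$$\Gamma\le\sum_e\mathbb E\|D_e\|_1^2\le\sum_e\mathbb E\|F-F^{(e)}\|_1^2.$$
Now (c) follows from (4). ∎

**Remark 1.** The matching $M$ appears only in the analysis and is never computed. Its alternating paths may be arbitrarily long, so it is not produced by a local rule. This is harmless because only the ends of a path affect $F$.

**Theorem 1.** *Suppose all weights lie in $[w_{\max}/W,\,w_{\max}]$. For every policy $\Pi$, the output $H$ of Algorithm 1 satisfies*
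$$\mathbb E[\mu(H(X))]\ge(1-4\epsilon)\,\mathrm{val}(\Pi),\qquad\text{if }R\ge\frac{20\,W\ln(1/\epsilon)}{\epsilon^2\min\{p,\epsilon^2\}}.$$

*Proof.* Put $\tau:=\ln(1/\epsilon)/R$ and $Q:=q(E)$. Then
$$\frac1R\le\tau\le\frac{\epsilon^2\min\{p,\epsilon^2\}}{20W},\qquad w_{\max}Q\le W\,\mathrm{val}(\Pi).\tag{5}$$
Let $C:=\{e:q_e>\tau\}$, $N:=E\setminus C$ and $x_e:=(1-\epsilon)q_e$. We match the edges of $C$ first and then use $N$ on the remaining vertices.

**Step 1.** Let $M^\circ$ be $\Pi(X)\cap C$ or $\emptyset$, according to an independent coin with probabilities $1-\epsilon$ and $\epsilon$. Take $M,F,f,\Gamma$ from Proposition 1.

Here $c_v$ is the sum of $x_e$ over the edges of $C$ at $v$. Let $n_v$ be the corresponding sum over $N$. Since $c_v+n_v\le1-\epsilon$,
$$f_v\ge n_v+\epsilon,\qquad\Gamma\le8Q,\qquad\sum_v\frac{n_v}{f_v}\le\sum_v(n_v+c_v)\le2Q.\tag{6}$$
The last bound uses $n/(1-c)\le n+c$, which holds whenever $n+c<1$.

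Each edge of $C$ lies in $H$ with probability at least $1-\exp(-R\tau)=1-\epsilon$, and $H$ is independent of $M$. Therefore
$$\mathbb E[w(M\cap H)]\ge\frac{(1-\epsilon)^2}{1+\epsilon}\sum_{e\in C}w_eq_e\ge(1-3\epsilon)\sum_{e\in C}w_eq_e.\tag{7}$$

**Step 2.** For $e=uv\in N$, let $t_e$ be the number of simulated matchings that contain $e$. Define
$$s_e:=\frac{(1-\epsilon)\,t_eX_e}{Rp_e},\qquad Y_v:=\frac{F_v}{f_v},\qquad y_e:=s_eY_uY_v.$$
The vector $s$ is independent of $F$. Moreover, $y$ is supported on edges of $H(X)$ whose endpoints are both left free by $M$. Since $t_e$ is binomial, (5) gives
$$\mathbb E[s_e]=x_e,\qquad\mathbb E[s_e^2]\le x_e\frac{1/R+q_e}{p}\le\frac{2\tau}{p}x_e.\tag{8}$$
Distinct edges $e,e'$ at a common vertex never lie in the same matching. Hence $\mathbb E[t_et_{e'}]=R(R-1)q_eq_{e'}$, and so $\mathrm{Cov}(s_e,s_{e'})\le0$.

We have $\mathbb E[y_{uv}]=x_{uv}\big(1+\mathrm{Cov}(F_u,F_v)/(f_uf_v)\big)$. By (6),
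$$\sum_{e\in N}w_e\mathbb E[y_e]\ge\sum_{e\in N}w_ex_e-w_{\max}\frac{\tau\Gamma}{2\epsilon^2}\ge\sum_{e\in N}w_ex_e-w_{\max}\frac{\tau Q}{\epsilon^3}.\tag{9}$$

**Step 3.** We bound the extent to which $y$ overloads the vertices. Let $\sigma_u:=\sum_{e\ni u}y_e+\max_{e\ni u}y_e$. With $v$ ranging over the neighbors of $u$ in $N$, put
$$A_u:=\sum_v(s_{uv}-x_{uv})Y_v,\qquad B_u:=\sum_vx_{uv}(Y_v-1),\qquad m_u:=\max_vs_{uv}Y_v,$$
where an empty maximum is zero. Then $\sigma_u=Y_u(n_u+A_u+B_u+m_u)$. Since $Y_u\in\{0,1/f_u\}$ and $f_u\ge n_u+\epsilon$, inequality (2) gives
$$(\sigma_u-1)_+\le Y_u(A_u+B_u+m_u-\epsilon)_+\le\frac3{4\epsilon}Y_u(A_u^2+B_u^2+m_u^2).\tag{10}$$

Conditionally on $F$, both $A_u^2$ and $m_u^2$ have expectation at most $(2\tau/p)\sum_vx_{uv}Y_v^2$. This follows from (8) and, for $A_u$, from the nonpositive covariances. Also,
$$\mathbb E[Y_uY_v^2]\le\frac1{f_v}+\frac{|\mathrm{Cov}(F_u,F_v)|}{\epsilon^3}.$$
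Using (5) and (6), we obtain
$$\sum_u\mathbb E[Y_u(A_u^2+m_u^2)]\le\frac{4\tau}p\Big(2Q+\frac{\tau\Gamma}{\epsilon^3}\Big)\le\frac{12\tau Q}p.$$

For the remaining term, note that $Y_u\le1/\epsilon$ and $\sum_ux_{uv}x_{uv'}\le\tau n_v\le\tau f_v$. Therefore
$$\sum_u\mathbb E[Y_uB_u^2]\le\frac1\epsilon\sum_{v,v'}\frac{|\mathrm{Cov}(F_v,F_{v'})|}{f_vf_{v'}}\sum_ux_{uv}x_{uv'}\le\frac{\tau\Gamma}{\epsilon^2}\le\frac{8\tau Q}{\epsilon^2}.$$
Substituting both estimates into (10),
$$\sum_u\mathbb E(\sigma_u-1)_+\le\Big(\frac{9\tau}{\epsilon p}+\frac{6\tau}{\epsilon^3}\Big)Q.\tag{11}$$

**Step 4.** By Lemma 1, (9) and (11), the support of $y$ contains a matching of expected weight at least
$$\sum_{e\in N}w_ex_e-\Big(\frac{9\tau}{\epsilon p}+\frac{7\tau}{\epsilon^3}\Big)w_{\max}Q\ \ge\ (1-\epsilon)\sum_{e\in N}w_eq_e-\epsilon\,\mathrm{val}(\Pi),$$
where the last inequality uses (5). This matching shares no vertex with $M$. Adding (7) completes the proof. ∎

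### 3.2 Query complexity for arbitrary weights

Proposition 1 counts vertices without regard to weight, which is the source of the factor $W$ in Theorem 1. Algorithm 2 avoids this factor by working on windows of ratio $\epsilon^{-3}$.

**Theorem 2.** *For arbitrary positive weights, the output $H$ of Algorithm 2 has maximum degree at most $7R$ and satisfies*
$$\mathbb E[\mu(H(X))]\ge(1-91\epsilon)\,\mathrm{OPT},\qquad\text{if }R\ge\frac{20\ln(1/\epsilon)}{\epsilon^5\min\{p,\epsilon^2\}}.$$

*Proof.* The degree bound holds by construction. Let $H_j$ be the output on $\mathcal W_j$, and let $\mathrm{OPT}_j:=\mathbb E[\mu(\mathcal W_j(X))]$. Each class lies in at most three windows, so Lemma 2(a) gives $\sum_j\mathrm{OPT}_j\le12\,\mathrm{OPT}$.

**Step 1.** Theorem 1 with $W=\epsilon^{-3}$ gives $\mathbb E[\mu(H_j(X))]\ge(1-4\epsilon)\mathrm{OPT}_j$. Apply Lemma 2(b) with $S=E(X)$ and $S'=H_0(X)$, and take expectations:
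$$\mathbb E[\mu(H_0(X))]\ge\mathrm{OPT}-4\epsilon\sum_j\mathrm{OPT}_j-19\epsilon\,\mathrm{OPT}\ge(1-67\epsilon)\,\mathrm{OPT}.$$

**Step 2.** It remains to bound the loss from pruning. Let $b_v$ be the largest weight of an edge of $H_0$ at $v$ that $v$ does not retain, with $b_v=0$ if there is none. Pruning reduces the weight of any matching by at most $\sum_vb_v$.

Suppose $b_v>0$ and the corresponding edge lies in class $i$. The $7R$ edges retained by $v$ lie in classes $i$ and above. At most $3R$ edges of $H_0$ at $v$ belong to any one class. Hence at least $R$ retained edges lie in classes $i+2$ and above, and each of these weighs at least $b_v/\epsilon$.

It follows that $\sum_vb_v\le2\epsilon\,w(H_0)/R$. Finally, $\mathbb E[w(H_0)]\le R\sum_j\mathrm{OPT}_j\le12R\cdot\mathrm{OPT}$. The expected loss is therefore at most $24\epsilon\,\mathrm{OPT}$. ∎

**Remark 2.** Replacing $\epsilon$ with $\epsilon/91$ answers the question of Section 1. Algorithm 2 computes at most $R|E|$ maximum-weight matchings, so it runs in time polynomial in the input size, $1/\epsilon$ and $1/p$.

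**Remark 3.** Algorithm 1 itself, with a maximum-weight policy, is also linear in $1/p$ for arbitrary weights, at a worse rate in $\epsilon$. Let $h:=\lceil1/\epsilon\rceil$. Ignore the classes in the residue modulo $h$ that contributes least to $\sum_ew_eq_e$. This costs at most $\epsilon\,\mathrm{OPT}$.

The other classes form groups of weight ratio at most $\epsilon^{-h}$, and Theorem 1 applies to the restriction of the policy to each group. Merge the resulting matchings greedily, from heavy to light. A kept edge of weight $w$ blocks weight at most $2w\sum_{t\ge1}\epsilon^t\le3\epsilon w$. Thus $R=\epsilon^{-O(1/\epsilon)}/p$ gives the ratio $1-8\epsilon$.

### 3.3 Near-optimal dependence on the accuracy

By Proposition 2(b), no analysis of Algorithm 1 can improve on $1/(\epsilon^2p)$. The next procedure assigns more queries to vertices that are seldom free. Its analysis uses stability twice: once for the crucial matching and once for a minimum vertex cover of the sampled edges.

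**Theorem 3.** *Suppose all weights equal one. Put $\ell:=\lceil\log_2(1/\epsilon)\rceil$ and*
$$K:=\max\Big\{\frac{16\ell}{\epsilon p},\ \frac{110}{\epsilon^4}\Big\}.$$
*For every policy $\Pi$, there is a random query set $H$ of maximum degree at most $3K\ell^2$ such that $\mathbb E[\mu(H(X))]\ge(1-5\epsilon)\,\mathrm{val}(\Pi)$.*

*Proof.* Let $Q:=q(E)=\mathrm{val}(\Pi)$ and $\theta_v:=\sum_{e\ni v}q_e\le1$, so that $\sum_v\theta_v=2Q$. Delete edges with $q_e=0$ and vertices with $\theta_v=0$. Put $\alpha_k:=2^{-k-1}$ for $k=1,\dots,\ell$. Then $\epsilon/4\le\alpha_k\le1/4$.

**Step 1.** We first partition the edges. Start with $E_1:=E$ and $C:=\emptyset$. At level $k$, set $S:=E_k$ and $E_{k+1}:=\emptyset$. For the current $S$, write
$$a_v:=\frac1{\theta_v}\sum_{e\in S,\ e\ni v}q_e.$$
Apply the following rules until neither applies, always giving priority to the first.

1. If $0<a_v<\alpha_k$, move all edges of $S$ at $v$ to $E_{k+1}$.
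2. If $uv\in S$ and $\alpha_kKq_{uv}>a_ua_v$, move $uv$ to $C$.

Call the final set $N_k$ and the final values $a_v^k$. For every $uv\in N_k$,
$$a_u^k,\,a_v^k\ge\alpha_k,\qquad r_{uv}:=\frac{\alpha_kKq_{uv}}{a_u^ka_v^k}\le1.\tag{12}$$
Rule 1 is used at most once per vertex at each level, so $q(E_{k+1})\le\alpha_k\sum_v\theta_v=2^{-k}Q$. Hence
$$q(N_k)\le4\alpha_kQ,\qquad q(C)+\sum_kq(N_k)\ge(1-\epsilon)Q.\tag{13}$$

When rule 2 removes an edge at $u$, we have $a_u\ge\alpha_k$, and $a_u$ decreases by at least $q_{uv}>a_u/K$. This can happen at most $1+K\ln(1/\alpha_k)\le2K\ell$ times per level. Thus $C$ has maximum degree at most $2K\ell^2$.

**Step 2.** Sample each $e\in\bigcup_kN_k$ independently with probability $r_e$. Let $H'$ consist of $C$ and the sampled edges. Obtain $H$ by deleting the sampled edges at every vertex that has more than $2K\ell$ of them. The maximum degree of $H$ is then at most $3K\ell^2$.

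By (12), the number of sampled edges at $u$ has mean and variance at most $K\ell\theta_u$. By Chebyshev's inequality, it exceeds $2K\ell$ with probability at most $\theta_u/(K\ell)$. Each such vertex costs a matching at most one edge, so the expected loss is at most $2Q/(K\ell)\le\epsilon Q$. It suffices to prove
$$\mathbb E[\mu(H'(X))]\ge(1-4\epsilon)Q.\tag{14}$$

**Step 3.** Apply Proposition 1 to $M^\circ:=\Pi(X)\cap C$. Then $\mathbb E|M|\ge(1-\epsilon)q(C)$ and $\Gamma\le8Q$. Moreover,
$$\sum_ka_v^k\le1-c_v/\theta_v\le1-c_v\le f_v.$$
We may therefore give each free vertex $v$, independently, at most one label $(k,s)$ with $s\in\{+,-\}$, choosing each label with probability $a_v^k/(2f_v)$. Let $I_v^{k,s}$ be the indicator that $v$ is free and receives $(k,s)$. Its mean is $a_v^k/2$.

Fix $k$ and write $a_v$ for $a_v^k$. Call $uv\in N_k$ *usable* if its endpoints have the labels $(k,+)$ and $(k,-)$ in some order. Put
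$$z_{uv}:=\frac{2(1-\epsilon)q_{uv}}{a_ua_v}\cdot\mathbf 1\{uv\text{ is usable}\}.$$
By (12) and $f_v\ge a_v$,
$$\mathbb E[z_{uv}]=(1-\epsilon)q_{uv}\frac{\mathbb E[F_uF_v]}{f_uf_v}\ge(1-\epsilon)q_{uv}-\frac{|\mathrm{Cov}(F_u,F_v)|}{\alpha_kK}.$$
Summing over $N_k$ gives
$$\mathbb E[z(N_k)]\ge(1-\epsilon)q(N_k)-\frac{Q}{\alpha_k^2K}.\tag{15}$$

Next we bound the overload of $z$. For a vertex $u$ with $a_u>0$, let
$$T_u^s:=\sum_{v:\,uv\in N_k}\frac{2q_{uv}}{a_ua_v}I_v^{k,-s},\qquad\text{so that }\mathbb E[T_u^s]=\theta_u\le1.$$
If $u$ has label $(k,s)$, its load $\sum_{e\ni u}z_e$ equals $(1-\epsilon)T_u^s$. By (2), the load exceeds one by at most $(T_u^s-\theta_u)^2/(4\epsilon)$.

For $v\ne v'$,
$$\mathrm{Cov}(I_v^{k,s},I_{v'}^{k,s})=\frac{a_va_{v'}}{4f_vf_{v'}}\mathrm{Cov}(F_v,F_{v'}).$$
Therefore, with all edge sums taken over $N_k$,
$$\sum_u\mathrm{Var}(T_u^s)\le\sum_{v\ne v'}|\mathrm{Cov}(F_v,F_{v'})|\sum_u\frac{q_{uv}}{a_uf_v}\cdot\frac{q_{uv'}}{a_uf_{v'}}\;+\;\sum_{u,v}\frac{2q_{uv}^2}{a_u^2a_v}.$$
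By (12), we have $q_{uv'}/(a_uf_{v'})\le1/(\alpha_kK)$ and $\sum_uq_{uv}/(a_uf_v)\le1/\alpha_k$. The first term is thus at most $8Q/(\alpha_k^2K)$. The second is at most $2\sum_u\theta_u/(\alpha_kK)\le Q/(\alpha_k^2K)$. Summing over the two signs and combining with (15),
$$\mathbb E\Big[z(N_k)-\sum_u\Big(\sum_{e\ni u}z_e-1\Big)_+\Big]\ge(1-\epsilon)q(N_k)-\frac{5Q}{\epsilon\alpha_k^2K}.\tag{16}$$

**Step 4.** Let $J_k$ be the set of edges of $N_k$ that are usable, sampled and realized. Condition on $M$ and the labels. The usable edges form a bipartite graph, and each enters $J_k$ independently with probability $r_ep_e\ge d_kz_e$, where $d_k:=\alpha_kKp/2$. Lemma 3 and (16) give
$$\mathbb E[\mu(J_k)]\ge(1-\epsilon)q(N_k)-\frac2{d_k}q(N_k)-\frac{5Q}{\epsilon\alpha_k^2K}.$$

By (13), $2q(N_k)/d_k\le16Q/(Kp)\le\epsilon Q/\ell$. Also, $\sum_k\alpha_k^{-2}\le64/(3\epsilon^2)$. Each of the two error terms therefore sums over $k$ to at most $\epsilon Q$.

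The sets $M,J_1,\dots,J_\ell$ lie in $H'(X)$ and are pairwise vertex-disjoint. Using (13) once more,
$$\mathbb E[\mu(H'(X))]\ge(1-\epsilon)\Big(q(C)+\sum_kq(N_k)\Big)-2\epsilon Q\ge(1-4\epsilon)Q.$$
This is (14). ∎

**Remark 4.** The procedure uses the marginals $q$, but it does not need them exactly. Any vector $q'$ with $0\le q'\le q$ is the marginal vector of the policy that keeps each edge $e$ of $\Pi(X)$ with probability $q'_e/q_e$. Lower confidence bounds obtained by simulation can therefore be used in place of $q$.

## 4 Conclusion

For every fixed accuracy, the non-adaptive query complexity of stochastic matching is $\Theta(1/p)$, in general graphs and with arbitrary weights. The dependence on $1/\epsilon$ is polynomial, and it cannot be less than linear. For unit weights and $p\le\epsilon^3$, the complexity is $1/(\epsilon p)$ up to logarithms in $1/\epsilon$. The common ingredient is the average replace-one bound (4), which controls correlations without any locality. We have not determined the exact power of $1/\epsilon$ for arbitrary weights, or for unit weights when $p>\epsilon^3$.

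## Appendix A. Auxiliary results

**Lemma 1.** *Let $y\in\mathbb R_+^E$ and $\sigma_v:=\sum_{e\ni v}y_e+\max_{e\ni v}y_e$. The support of $y$ contains a matching of weight at least*
$$\sum_ew_ey_e-w_{\max}\sum_v(\sigma_v-1)_+.$$

*Proof.* Put $y'_{uv}:=y_{uv}/\max\{1,\sigma_u,\sigma_v\}$. Then
$$\sum_e(y_e-y'_e)\le\sum_{v:\,\sigma_v>1}\Big(1-\frac1{\sigma_v}\Big)\sum_{e\ni v}y_e\le\sum_v(\sigma_v-1)_+.$$

Let $d_v$ and $b_v$ be the sum and the maximum of $y'$ at $v$, so that $d_v+b_v\le1$. Consider a set of $k$ vertices. Because the graph is simple, the $y'$-mass of the edges at $v$ inside this set is at most
$$\min\{d_v,(k-1)b_v\}\le\frac{k-1}k(d_v+b_v)\le\frac{k-1}k.$$
The set therefore spans mass at most $(k-1)/2$.

By the theorem of Edmonds (1965), a nonnegative vector is a convex combination of matchings if its load is at most one at each vertex and it spans at most $(k-1)/2$ on each vertex set of odd size $k$. One of the matchings in such a combination for $y'$ has weight at least $\sum_ew_ey'_e$. ∎

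**Lemma 2.** *Let $S'\subseteq S\subseteq E$, and put $\mu_j:=\mu(S\cap\mathcal E_j)$ and $\delta_j:=\mu(S\cap\mathcal W_j)-\mu(S'\cap\mathcal W_j)$. Then:*

*(a) $\sum_j\mu_j\le4\mu(S)$;*

*(b) $\mu(S)-\mu(S')\le\sum_{j:\,\mathcal E_j\ne\emptyset}\delta_j+19\epsilon\,\mu(S)$.*

*Proof.* **(a)** Take an optimal matching in each class $S\cap\mathcal E_j$ of a fixed parity. Scan their edges from heavy to light, keeping an edge when it is disjoint from those already kept. A kept edge of weight $w$ blocks at most two edges in each lower class of that parity. Their total weight is at most $2w(\epsilon+\epsilon^3+\cdots)\le w$. Each parity therefore contributes at most $2\mu(S)$.

**(b)** Start from an optimal matching $M$ of $S$. For each nonempty class $j$ in turn, we eliminate the edges of $M$ in $\mathcal E_j\setminus S'$ while adding only edges of $S'$.

Call those edges *bad*. Call an edge of $M$ *light* if its class is at most $j-2$, and *heavy* if its class is at least $j+2$. Edges of these three kinds are *special*. Let $M'$ be an optimal matching of $S'\cap\mathcal W_j$. It contains no special edge.

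The components of $M\cup M'$ are paths and cycles. Two special edges are *consecutive* if some stretch of a component joins them without containing another special edge. Each special edge is consecutive to at most two others. From every consecutive bad–light pair, delete the light edge. From every consecutive bad–heavy pair, delete the bad edge.

The matching $M$ has at most $\epsilon^i\mu_i$ edges in class $i$. Charging the first kind of deletion to the bad edge and the second to the heavy edge, the deleted weight is at most
$$2\epsilon\mu_j+2\sum_{i\ge j+2}\epsilon^{i-j-1}\mu_i.\tag{17}$$

Let $M''$ be what remains of $M$, and let $P$ be the union of the components of $M''\cup M'$ that contain a bad edge. No light or heavy edge lies in $P$. Otherwise a stretch of $P$ would contain a consecutive pair from which neither edge had been deleted.

Hence $(M'\setminus P)\cup(M''\cap P)$ is a matching in $S\cap\mathcal W_j$, and so $w(M''\cap P)-w(M'\cap P)\le\delta_j$. Replace $M$ with $(M''\setminus P)\cup(M'\cap P)$. This matching has no bad edge, and its weight has decreased by at most $\delta_j$ plus (17).

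After all classes are treated, $M\subseteq S'$. By (a), the sum of (17) over $j$ is at most $\big(2\epsilon+2\epsilon/(1-\epsilon)\big)\cdot4\mu(S)\le19\epsilon\,\mu(S)$. ∎

**Lemma 3.** *Let $B$ be a bipartite graph with unit weights, let $z\in\mathbb R_+^B$, and let $d>0$. Suppose $J\subseteq B$ contains each edge $e$ independently with probability $\rho_e\ge dz_e$. Then*
$$\Big(1+\frac2d\Big)\mathbb E[\mu(J)]\ge z(B)-\sum_v\Big(\sum_{e\ni v}z_e-1\Big)_+.$$

*Proof.* We construct a canonical vertex cover and show that it is stable when one edge is left out.

Fix a maximum matching $M$ of $J$. Search along alternating paths from the unmatched left vertices, and let $Z$ be the set of vertices reached. By König's construction, the left vertices outside $Z$ together with the right vertices in $Z$ form a vertex cover $T$ of $J$ with $|T|=|M|$.

Let $J_0$ consist of $M$ and the edges by which the right vertices of $Z$ were first reached. All of these right vertices are matched, so $|J_0|\le2\mu(J)$.

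Suppose $J_0\subseteq J'\subseteq J$. A minimum vertex cover of $J'$ contains one endpoint of each edge of $M$ and nothing else. By induction along the search, it omits the left vertices of $Z$ and contains the right vertices of $Z$. Thus $T$ is the unique minimum vertex cover of $J'$ with the fewest right vertices.

This property defines a cover $T(J)$ that does not depend on the choice of $M$. It also shows that $T(J\setminus e)=T(J)$ for all but at most $2\mu(J)$ edges $e\in J$. Since $J\setminus e$ is independent of the event $e\in J$,
$$\sum_e\rho_e\Pr[T(J\setminus e)\text{ misses }e]=\mathbb E\,\big|\{e\in J:T(J\setminus e)\text{ misses }e\}\big|\le2\,\mathbb E[\mu(J)].$$

If $T(J)$ misses $e$, then $e\notin J$, so $T(J\setminus e)$ misses $e$ as well. The edges missed by $T(J)$ therefore have expected $z$-mass at most $2\,\mathbb E[\mu(J)]/d$. The edges it covers have $z$-mass at most $|T(J)|+\sum_v(\sum_{e\ni v}z_e-1)_+$. Since $|T(J)|=\mu(J)$, the claim follows. ∎

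## Appendix B. Lower bounds on query complexity

**Proposition 2.** *Let $p\le1/2$ and $\epsilon\le1/32$. There is a graph with unit weights and all $p_e=p$ on which the following hold.*

*(a) Every $\epsilon$-accurate query set with maximum degree at most $\Delta$ has $\Delta>1/(32\epsilon p)$.*

*(b) Algorithm 1, with any maximum-matching policy, is $\epsilon$-accurate only if $R>1/(1024\epsilon^2p)$.*

*Proof.* Take a clique on $n$ vertices, with $n$ large, and attach $h$ private leaves to each clique vertex. Let $h$ be the least integer with $\delta:=(1-p)^h\le16\epsilon$. Then $\delta\ge8\epsilon$. Call a clique vertex *stranded* if none of its leaf edges is realized. This happens with probability $\delta$, independently across vertices.

Every clique vertex that is not stranded can be matched to a leaf. The realized graph on the stranded vertices is a random graph of constant density, so with probability tending to one it has no independent set of size $\sqrt n$. A maximal matching then covers all but $o(n)$ of the stranded vertices. Hence
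$$n(1-\delta/2)-o(n)\le\mathrm{OPT}\le n.$$

Let $m$ be the expected number of clique edges in $H$. Each edge of a realized matching either meets a clique vertex that is not stranded or joins two stranded vertices. Therefore
$$\mathbb E[\mu(H(X))]\le n(1-\delta)+p\delta^2m.$$
If $m\le n/(4p\delta)$, this falls short of $\mathrm{OPT}$ by at least $n\delta/4-o(n)>\epsilon\,\mathrm{OPT}$. So $\epsilon$-accuracy requires $m>n/(4p\delta)$.

For (a), use $m\le n\Delta/2$ and $\delta\le16\epsilon$.

For (b), a matching with $a$ leaf edges and $b$ clique edges satisfies $a+2b\le n$, that is, $b\le n-(a+b)$. A maximum matching thus has at most $n-\mathrm{OPT}\le n\delta$ clique edges in expectation. Hence $m\le Rn\delta$, which gives $R>1/(4p\delta^2)\ge1/(1024\epsilon^2p)$. ∎
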